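\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\xx}{\boldsymbol{\xi}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Gsh}{\Gamma_{\rm shock}}
\newcommand{\Gw}{\Gamma_{\rm wall}}
\newcommand{\Gsy}{\Gamma_{\rm sym}}
\newcommand{\rsh}{\rho_{\rm sh}}
\newcommand{\tw}{\theta_{\rm w}}

\title{Uniqueness of Self-Similar Transonic Shocks\\
and of the Prandtl--Meyer Reflection for Potential Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

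\begin{document}
\maketitle

\begin{abstract}
We study the uniqueness of two-dimensional self-similar potential flows in
which a curved transonic shock is a free boundary. We first show, in a general
framework, that the density behind such a shock never exceeds the density
behind the plane shock that produces the same velocity. We then show that this
inequality yields a comparison principle which holds across shocks. As a
consequence, the Prandtl--Meyer reflection of a supersonic stream by a ramp is
unique for every ramp angle below detachment. The competing solutions may have
a weak or a strong shock, attached or detached, and need not be convex or
monotone. The same argument proves uniqueness for the symmetric Riemann problem
with four shocks, and extends the known uniqueness of regular reflection to
non-convex and to attached competitors.

\medskip\noindent
\textbf{Keywords:} transonic shock, free boundary, uniqueness, comparison
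principle, potential flow, Prandtl--Meyer reflection, Riemann problem.

\noindent
\textbf{Mathematics Subject Classification:} 35R35, 35M12, 35A02, 35L67, 76H05.
\end{abstract}

\section{Introduction}

This paper addresses the uniqueness of self-similar solutions of the Euler
equations for potential flow that contain a curved transonic shock. Such a
shock separates a uniform state from a non-uniform subsonic flow. It is a free
boundary for a quasilinear elliptic equation which may degenerate along sonic
arcs. Global solutions are known for three problems of this type:
\begin{enumerate}[(a)]
\item the regular reflection of a plane shock by a wedge
(Chen--Feldman \cite{CF10,CF18});
\item the Prandtl--Meyer reflection of a supersonic stream by a ramp
(Elling--Liu \cite{EL} for a range of parameters, and Bae--Chen--Feldman
\cite{BCF} for all angles below detachment);
\item the Riemann problem with four shocks
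(Chen--Cliffe--Huang--Liu--Wang \cite{CCHLW}).
\end{enumerate}
The existence proofs rest on degree theory and do not count the solutions. The
question matters especially for (b). There the self-similar solution is meant
to explain why a ramp selects the weaker of the two steady shocks, a problem
that goes back to Prandtl \cite{Pr}.

Three kinds of results bear on uniqueness. Elling \cite{El} and
\cite[Appendix B]{BCF} exclude the strong shock in natural classes of
solutions, but do not compare two solutions with a weak shock. Chen--Feldman
\cite{CF12} prove comparison principles for two solutions in a region where
both are subsonic, which does not cover the region between two different
shocks. Finally, Chen--Feldman--Xiang prove in \cite{CFX} that the shocks of the
admissible solutions of (a) and (b) are convex, and use this to establish
uniqueness for (a) among solutions with a convex shock. That theorem is stated,
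with an outline of the proof, in \cite{CFXu}, and the full version is the
preprint \cite{CFXp}. The proof continues each solution in the wedge angle up
to the normal reflection, and relies on the a priori estimates of \cite{CF18}.
To our knowledge, uniqueness has remained open for (b) and (c), even among
solutions with a convex shock.

We prove uniqueness for all three problems
(Theorems \ref{thm:PM}--\ref{thm:RR}). The class of competitors is fixed in
Definition \ref{def:single}. It consists of the flows with one reflected shock,
behind which the flow is $C^1$ and is subsonic outside the usual uniform
supersonic zones. We assume no convexity and no monotonicity. We do not
prescribe the type of the shock at the wall, or whether it is attached to the
vertex. The proof compares two solutions directly, and needs no estimate near
the sonic arcs or the corners.

The main new fact is a pointwise bound, which we call the \emph{polar
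inequality}. At each point behind the shock, the density is at most the density
behind the plane shock that gives the upstream gas the same velocity. Its proof
is built on the two ideas by which convexity is obtained in \cite{CFX}. One is
that the Rankine--Hugoniot conditions order two shocks with parallel tangents
according to their distances from the center of the upstream state. The other
is that, for a function obeying the maximum principle in a plane domain, a
descending chain cannot cross an ascending one. In \cite{CFX} these ideas are
applied to a directional derivative of the potential. We apply them to the
potential minus one of its tangent planes.

The polar inequality is what a comparison argument needs. We test the
difference of the equations for two solutions with the square of the positive
part of their difference. Where both solutions are subsonic, the integrand is
positive, and this is the mechanism of \cite{CF12}. Between the two shocks, one
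solution is supersonic and ellipticity gives no sign. We show that the polar
inequality makes the integrand positive there too.

Our results do not assert uniqueness among all entropy solutions. Flows with
further shocks or with non-uniform supersonic patches, and flows that are not
self-similar, are outside the class considered.

In \S\ref{sec:2} we set up the framework and state the two general theorems.
Section \ref{sec:3} contains the basic lemmas. The polar inequality is proved
in \S\ref{sec:4} and the comparison principle in \S\ref{sec:5}. The three
problems are treated in \S\ref{sec:6}, and the appendix records an elementary
fact about paths.

Throughout, \emph{subsonic} and \emph{supersonic} refer to the pseudo-velocity.
A local extremum at a boundary point is always understood relative to the
closure of the domain.

\section{The Potential Flow Equation and the Main Theorems}\label{sec:2}

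\subsection{Self-similar potential flow}

Fix $\gamma>1$. The enthalpy and the sound speed are given by
$h(\rho)=(\rho^{\gamma-1}-1)/(\gamma-1)$ and $c^2=\rho^{\gamma-1}$. In the
variables $\xx=\mathbf{x}/t\in\R^2$, the pseudo-potential $\varphi$ of a
self-similar flow satisfies
\begin{equation}\label{eq:pf}
\operatorname{div}(\rho D\varphi)+2\rho=0,\qquad
h(\rho)+\varphi+\tfrac12|D\varphi|^2=B,
\end{equation}
where $B$ is a constant. The velocity of the gas is $D\varphi+\xx$, and a
\emph{constant state} is a solution with constant velocity.

In each problem a constant state $\varphi_\infty$, with density $\rho_\infty$
and sound speed $c_\infty$, lies upstream of the curved shock. After a
translation of $\xx$ and the addition of a constant to $\varphi$ and $B$, we
have
\begin{equation}\label{eq:norm}
\varphi_\infty=-\tfrac12|\xx|^2,\qquad B=h(\rho_\infty).
\end{equation}
We always use this normalization, and we write
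\[
\phi:=\varphi-\varphi_\infty,\qquad \chi:=\xx\cdot D\phi-\phi .
\]
Thus $D\phi$ is the velocity relative to the upstream gas, and the Bernoulli
law in \eqref{eq:pf} reads
\begin{equation}\label{eq:bern}
h(\rho)-h(\rho_\infty)=\chi-\tfrac12|D\phi|^2
=-\phi+\tfrac12\big(|\xx|^2-|D\varphi|^2\big).
\end{equation}
The flow is \emph{subsonic} at a point if $|D\varphi|\le c$ there, that is, if
\begin{equation}\label{eq:sub}
\tfrac{\gamma+1}{2}|D\varphi|^2+(\gamma-1)\varphi\le c_\infty^2 .
\end{equation}
It is \emph{strictly subsonic} if the inequality is strict, and
\emph{supersonic} if the inequality fails. Where $\varphi$ is $C^2$, equation
\eqref{eq:pf} is equivalent to
\begin{equation}\label{eq:nondiv}
\sum_{i,j=1}^2\big(c^2\delta_{ij}-\varphi_{\xi_i}\varphi_{\xi_j}\big)
\phi_{\xi_i\xi_j}=0,
\end{equation}
and this equation is elliptic where the flow is strictly subsonic.

\subsection{Weak solutions and plane shocks}

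\begin{defi}\label{def:weak}
Let $\Lambda\subset\R^2$ be a Lipschitz domain. A function
$\varphi\in C^{0,1}_{\rm loc}(\overline\Lambda)$ is a \emph{weak solution} in
$\Lambda$ if the Bernoulli law defines a density $\rho>0$ almost everywhere and
\begin{equation}\label{eq:weak}
\int_\Lambda\big(\rho D\varphi\cdot D\zeta-2\rho\zeta\big)\,d\xx=0
\qquad\text{for all }\zeta\in C_c^\infty(\R^2).
\end{equation}
\end{defi}

This includes the slip condition on $\partial\Lambda$. Since $\rho$ and
$D\varphi$ are locally bounded, \eqref{eq:weak} also holds for every Lipschitz
function $\zeta$ on $\overline\Lambda$ with bounded support.

Let $\Gsh$ be a $C^1$ curve with the state $\varphi_\infty$ on one side, and
let $\bn$ be its unit normal pointing to that side. The Rankine--Hugoniot and
entropy conditions for the flow $\varphi$ on the other side are
\begin{equation}\label{eq:RH}
\phi=0,\qquad
\rho D\varphi\cdot\bn=\rho_\infty D\varphi_\infty\cdot\bn,\qquad
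D\varphi_\infty\cdot\bn<D\varphi\cdot\bn<0 .
\end{equation}

For $r\ge0$, let $\rsh(r)$ be the root $\rho\ge\rho_\infty$ of
\begin{equation}\label{eq:hug}
r^2=2\,\frac{\rho-\rho_\infty}{\rho+\rho_\infty}\,
\big(h(\rho)-h(\rho_\infty)\big).
\end{equation}
The right side increases strictly from $0$ to $\infty$, so $\rsh$ is well
defined, continuous and strictly increasing. Set
\begin{equation}\label{eq:Psi}
\Psi(r):=h(\rsh(r))-h(\rho_\infty)+\tfrac12r^2,\qquad
d(r):=\frac{\Psi(r)}{r}=\frac{\rsh(r)\,r}{\rsh(r)-\rho_\infty}\quad(r>0).
\end{equation}
The last equality follows from \eqref{eq:hug}. The plane shock that gives the
upstream gas the velocity $\bq\ne0$ has normal $\bq/|\bq|$ and speed
$d(|\bq|)$. Behind it, $\phi=\bq\cdot\xx-\Psi(|\bq|)$ and $\rho=\rsh(|\bq|)$.

\subsection{General framework}

\noindent\textbf{Framework (A).}
\begin{enumerate}[(i)]
\item $\cD$ is a bounded Jordan domain. Its boundary is the disjoint union of
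an open $C^1$ arc $\Gsh$ and a closed arc $\Gamma$.
\item $\phi\in C(\overline\cD)\cap C^1(\cD\cup\Gsh)$, and \eqref{eq:RH} holds
on $\Gsh$, with $\bn$ the outer normal of $\cD$.
\item There is an open set $\Omega\subset\cD$ in which $\varphi$ is a strictly
subsonic $C^2$ solution of \eqref{eq:pf}, and the set
$F:=D\phi(\cD\setminus\Omega)$ is finite.
\end{enumerate}
Condition (iii) allows uniform supersonic zones behind the shock. For
$\bq\in\R^2$ and $k\in\R$, we write
\begin{equation}\label{eq:w}
w_{\bq,k}(\xx):=\phi(\xx)-\bq\cdot\xx+k .
\end{equation}

\begin{thm}[Polar inequality]\label{thm:polar}
Assume Framework {\rm(A)} and the following condition on $\Gamma$.
\begin{enumerate}
\item[\rm(B)] There is a finite union of lines $E\subset\R^2$ with this
property. Let $w=w_{\bq,k}$ with $\bq\notin E$ and $k>\Psi(|\bq|)$. Then all
the points of $\Gamma$ at which $w$ has a negative local minimum lie on a
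closed subarc $\Gamma_w\subset\Gamma$, possibly a single point, and $w$ has no
local maximum at any point of $\Gamma_w$ other than its endpoints.
\end{enumerate}
Then
\begin{equation}\label{eq:polar}
\chi\le\Psi(|D\phi|),\qquad\text{equivalently}\qquad
\rho\le\rsh(|D\phi|),
\end{equation}
at every point of $\cD$.
\end{thm}

The two forms of \eqref{eq:polar} are equivalent by \eqref{eq:bern} and
\eqref{eq:Psi}. The inequality is sharp, since it is an identity behind a plane
shock.

\begin{thm}[Comparison across shocks]\label{thm:comp}
Let $\varphi$ and $\tilde\varphi$ be weak solutions in $\Lambda$, and let
$\Omega\subset\Lambda$ be bounded and open. Assume that
\begin{enumerate}
\item[\rm(C1)] in $\Omega$, the function $\varphi$ is $C^1$ and strictly
subsonic, $\varphi<\varphi_\infty$, and \eqref{eq:polar} holds;
\item[\rm(C2)] $\tilde\varphi\le\varphi$ in $\Lambda\setminus\Omega$;
\item[\rm(C3)] at almost every point of $\Omega$, either $\tilde\varphi$ is
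subsonic or $\tilde\varphi=\varphi_\infty$.
\end{enumerate}
Then $\tilde\varphi\le\varphi$ in $\Lambda$.
\end{thm}

\begin{rem}
Theorem \ref{thm:comp} requires no regularity of the shocks of $\tilde\varphi$
and no uniform ellipticity. Uniqueness will follow by applying it twice, with
the roles of the two solutions exchanged.
\end{rem}

\section{Basic Properties of Solutions}\label{sec:3}

\subsection{Shocks with parallel tangents}

The first lemma is a form of the monotonicity used in
\cite[Lemma 6.1.4]{CF18} and \cite[\S3.1]{CFX}.

\begin{lem}\label{lem:shock}
\begin{enumerate}[\rm(i)]
\item The function $d$ is strictly increasing, and $d(r)>r$ for $r>0$. In
particular, $\Psi(r)>r^2$ for $r>0$.
\item At a point $\xx$ of a shock satisfying \eqref{eq:RH}, there is $r>0$ such
that
\[
D\phi=r\bn,\qquad \xx\cdot\bn=d(r),\qquad \chi=\Psi(r).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) The bound $d(r)>r$ is clear from \eqref{eq:Psi}. Put $\rho=\rsh(r)$ and
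$s=1-\rho_\infty^2/\rho^2$, so that $s$ increases strictly with $r$. By
\eqref{eq:hug} and \eqref{eq:Psi},
\[
d^2=\frac{2\big(h(\rho)-h(\rho_\infty)\big)}{s},\qquad
\frac{dh}{ds}=\frac{\rho^2c^2}{2\rho_\infty^2}.
\]
Thus $h(\rho)-h(\rho_\infty)$ is a strictly convex function of $s$ that
vanishes at $s=0$. Its quotient by $s$ is therefore strictly increasing.

(ii) The first and third conditions in \eqref{eq:RH} give $D\phi=r\bn$ with
$0<r<\xx\cdot\bn$. The second reads
$\rho(\xx\cdot\bn-r)=\rho_\infty\,\xx\cdot\bn$. Hence $\rho>\rho_\infty$ and
$\xx\cdot\bn=\rho r/(\rho-\rho_\infty)$. Substituting $\chi=r\,\xx\cdot\bn$
into \eqref{eq:bern} gives \eqref{eq:hug}. So $\rho=\rsh(r)$, and the claims
follow from \eqref{eq:Psi}.
\end{proof}

\begin{lem}\label{lem:nomin}
Assume Framework {\rm(A)}, and let $k\ge\Psi(|\bq|)$. Then $w_{\bq,k}$ has no
negative local minimum on $\Gsh$.
\end{lem}

\begin{proof}
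Suppose that $w=w_{\bq,k}$ has a local minimum at $P\in\Gsh$. Then
$Dw(P)=-\lambda\bn$ with $\lambda\ge0$. By Lemma \ref{lem:shock}(ii),
$\bq=(r+\lambda)\bn$. So the plane shock with velocity $\bq$ is parallel to the
tangent of $\Gsh$ at $P$, and $|\bq|\ge r$. Since $\phi(P)=0$ and $d$ is
increasing,
\[
w(P)=k-\bq\cdot P=k-|\bq|\,d(r)\ge k-\Psi(|\bq|)\ge0 . \qedhere
\]
\end{proof}

\subsection{The maximum principle}

\begin{lem}\label{lem:mp}
Assume Framework {\rm(A)}, and let $w=w_{\bq,k}$ with $\bq\notin F$. If $w$
attains its maximum or its minimum over a connected open set $\cD'\subset\cD$
at a point of $\cD'$, then $w$ is constant in $\cD'$.
\end{lem}

\begin{proof}
At any point of $\cD'$ where the extremum is attained, $D\phi=\bq\notin F$, so
the point lies in $\Omega$. Near it, $w$ satisfies \eqref{eq:nondiv}, viewed as
a linear elliptic equation with continuous coefficients. By the strong maximum
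principle, $w$ is constant near that point. The set where the extremum is
attained is thus open and closed in $\cD'$.
\end{proof}

\subsection{Chains issuing from a saddle point}

The next lemma takes the place of the minimal and maximal chains of
\cite[\S3.3]{CFX}. We use paths in level sets instead of chains of balls.

\begin{lem}\label{lem:saddle}
Assume Framework {\rm(A)}, and let $w=w_{\bq,k}$ with $\bq\notin F$. Suppose
that, at some $\xx_0\in\Omega$,
\[
w(\xx_0)=0,\qquad Dw(\xx_0)=0,\qquad \det D^2w(\xx_0)<0 .
\]
Then $w$ has negative local minima at two distinct points
$M_1,M_2\in\partial\cD$. Moreover, each of the two open arcs of $\partial\cD$
between $M_1$ and $M_2$ contains a point where $w$ has a local maximum.
\end{lem}

\begin{proof}
Let $I\subset\Omega$ be a short closed segment centered at $\xx_0$, in the
direction of the eigenvector of $D^2w(\xx_0)$ with negative eigenvalue. Then
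$w<0$ on the two components $I_1,I_2$ of $I\setminus\{\xx_0\}$. The other
eigenvalue is positive, so $w$ takes positive values arbitrarily near $\xx_0$
on both sides of $I$. Let $U_i$ be the component of
$\{\xx\in\overline\cD: w(\xx)<0\}$ that contains $I_i$. It is relatively open
in $\overline\cD$, and $U_i\cap\cD$ is connected by Lemma \ref{lem:path}.

\smallskip
\textbf{1.} We claim that $U_1\ne U_2$. Otherwise, by Lemma \ref{lem:path},
some arc in $U_1\cap\cD$ joins $I_1$ to $I_2$. It does not pass through
$\xx_0$. Passing to a subarc, we may assume that it meets $I$ only at its
endpoints, one on $I_1$ and one on $I_2$. Together with the part of $I$ between
these endpoints, it forms a Jordan curve in $\cD$ on which $w\le0$. The
interior of this curve lies in $\cD$ and contains one side of $I$ near $\xx_0$.
So $w$ attains a positive maximum in that interior, contrary to
Lemma \ref{lem:mp}.

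\smallskip
\textbf{2.} The function $w$ vanishes on $\overline{U_i}\setminus U_i$. Hence
it attains its minimum over $\overline{U_i}$ at a point $M_i\in U_i$, which is
a negative local minimum. Since $w$ tends to zero along $I_i$, it is not
constant in $U_i\cap\cD$. By Lemma \ref{lem:mp}, $M_i\in\partial\cD$. By
Step 1, $M_1\ne M_2$.

\smallskip
\textbf{3.} Using Lemma \ref{lem:path}, join $M_i$ to $I_i$ by an arc in $U_i$
that lies in $\cD$ except for $M_i$, and stop the arc when it first meets
$I_i$. The two arcs are disjoint. With the part of $I$ between their ends, they
form a crosscut $\sigma$ of $\cD$ from $M_1$ to $M_2$, on which $w\le0$.

The crosscut divides $\cD$ into two Jordan domains. Each is bounded by $\sigma$
and one of the two boundary arcs between $M_1$ and $M_2$, and each contains one
side of $I$ near $\xx_0$. Let $\cD'$ be either of them. The maximum of $w$ over
$\overline{\cD'}$ is positive. It is not attained on $\sigma$, and by
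Lemma \ref{lem:mp} it is not attained in $\cD'$. So it is attained on the open
boundary arc. Near such a point $\overline{\cD'}$ coincides with
$\overline\cD$, and the point is a local maximum of $w$.
\end{proof}

\section{Proof of Theorem \ref{thm:polar}: The Polar Inequality}\label{sec:4}

Suppose that the open set
\[
G:=\{\xx\in\cD:\ \chi(\xx)>\Psi(|D\phi(\xx)|)\}
\]
is not empty. We reach a contradiction in three steps.

\medskip\noindent
\textbf{Step 1. The Hessian of $\phi$ does not vanish identically in
$G\cap\Omega$.}
Otherwise $D\phi$ takes at most countably many values in $G\cap\Omega$, and
hence in $G$, because $F$ is finite. Being continuous, $D\phi$ is then constant
on a component $G_0$ of $G$. So $\phi$ is affine in $G_0$, and
$\chi-\Psi(|D\phi|)$ is a positive constant there. It follows that $G_0$ is
relatively closed in $\cD$, so that $G_0=\cD$. This is impossible, since
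$\chi=\Psi(|D\phi|)$ on $\Gsh$ by Lemma \ref{lem:shock}(ii).

\medskip\noindent
\textbf{Step 2. Choice of a tangent plane.}
Take a point of $G\cap\Omega$ at which $D^2\phi\ne0$. By \eqref{eq:nondiv} and
ellipticity, $\det D^2\phi<0$ there, so $D\phi$ is a local diffeomorphism. The
set $E\cup F$ has empty interior. We can therefore find a nearby point
$\xx_0\in G\cap\Omega$ with
\[
\det D^2\phi(\xx_0)<0,\qquad \bq:=D\phi(\xx_0)\notin E\cup F .
\]
Put $k:=\chi(\xx_0)$ and $w:=w_{\bq,k}$. Then $w$ is the difference between
$\phi$ and its tangent plane at $\xx_0$. Moreover $k>\Psi(|\bq|)$, because
$\xx_0\in G$.

\medskip\noindent
\textbf{Step 3. The contradiction.}
Lemma \ref{lem:saddle} gives two distinct points $M_1,M_2\in\partial\cD$ at
which $w$ has negative local minima. By Lemma \ref{lem:nomin}, they do not lie
on $\Gsh$. By condition (B), both lie on $\Gamma_w$. The open subarc of
$\Gamma_w$ between them contains a local maximum of $w$, again by
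Lemma \ref{lem:saddle}. This contradicts (B). Hence $G$ is empty. \qed

\section{Proof of Theorem \ref{thm:comp}: Comparison across Shocks}\label{sec:5}

Regard the density as a function $\rho(U)$ of $U=(z,\bp)=(\varphi,D\varphi)$
through the Bernoulli law. Then
\begin{equation}\label{eq:drho}
\rho_z=-\frac{\rho}{c^2},\qquad D_{\bp}\rho=-\frac{\rho}{c^2}\,\bp .
\end{equation}
For two states $U=(z,\bp)$ and $\tilde U=(\tilde z,\tilde\bp)$, with densities
$\rho$ and $\tilde\rho$, define
\[
\cR(U,\tilde U):=(\tilde\rho\tilde\bp-\rho\bp)\cdot(\tilde\bp-\bp)
-(\tilde\rho-\rho)(\tilde z-z).
\]

\begin{lem}\label{lem:R1}
If $U$ is strictly subsonic, $\tilde U$ is subsonic, and $\tilde z\ne z$, then
$\cR(U,\tilde U)>0$.
\end{lem}

\begin{proof}
Put $y=\tilde z-z$, $\mathbf{m}=\tilde\bp-\bp$, and
$U_t=(z+ty,\bp+t\mathbf{m})=:(z_t,\bp_t)$. The left side of \eqref{eq:sub} is a
convex function of $U$. So $U_t$ is strictly subsonic for $0\le t<1$, and in
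particular its density $\rho_t$ and sound speed $c_t$ are positive. By
\eqref{eq:drho},
\begin{align*}
\frac{d}{dt}\Big[\rho_t\,(\bp_t\cdot\mathbf{m}-y)\Big]
&=\rho_t|\mathbf{m}|^2
-\frac{\rho_t}{c_t^2}\,(\bp_t\cdot\mathbf{m}+y)(\bp_t\cdot\mathbf{m}-y)\\
&=\rho_t\Big(|\mathbf{m}|^2-\frac{(\bp_t\cdot\mathbf{m})^2}{c_t^2}
+\frac{y^2}{c_t^2}\Big)>0 .
\end{align*}
The integral of the left side over $[0,1]$ is $\cR(U,\tilde U)$.
\end{proof}

\begin{lem}\label{lem:R2}
Suppose that, at a point $\xx$, the state $U=(\varphi,D\varphi)$ is strictly
subsonic, $\phi<0$, and \eqref{eq:polar} holds. Then $\cR(U,U_\infty)>0$, where
$U_\infty=(\varphi_\infty(\xx),-\xx)$.
\end{lem}

\begin{proof}
Suppose first that $\rho\le\rho_\infty$. By \eqref{eq:bern} and $\phi<0$,
\[
|\xx|<|D\varphi|<c\le c_\infty .
\]
So $U_\infty$ is subsonic, and Lemma \ref{lem:R1} applies.

Now suppose that $\rho>\rho_\infty$, and put $r=|D\phi|$. Since
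$D\varphi=D\phi-\xx$,
\begin{align*}
\cR(U,U_\infty)
&=(\rho D\varphi+\rho_\infty\xx)\cdot D\phi-(\rho-\rho_\infty)\phi\\
&=\rho r^2-(\rho-\rho_\infty)\chi-2(\rho-\rho_\infty)\phi .
\end{align*}
By \eqref{eq:polar}, $\rho_\infty<\rho\le\rsh(r)$, so $r>0$. The function
$\rho\mapsto\rho/(\rho-\rho_\infty)$ is decreasing. Hence \eqref{eq:polar} and
\eqref{eq:Psi} give
\[
\chi\le\Psi(r)=\frac{\rsh(r)\,r^2}{\rsh(r)-\rho_\infty}
\le\frac{\rho r^2}{\rho-\rho_\infty}.
\]
Therefore $\cR(U,U_\infty)\ge-2(\rho-\rho_\infty)\phi>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $\psi=\tilde\varphi-\varphi$ and $\psi^+=\max(\psi,0)$. By (C2), the
function $\zeta=(\psi^+)^2$ vanishes outside the bounded set $\Omega$. It is
Lipschitz, so we may use it in \eqref{eq:weak} for both solutions. Subtracting
the two identities and dividing by $2$, we obtain
\begin{equation}\label{eq:key}
\int_\Omega\psi^+\,
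\cR\big((\varphi,D\varphi),(\tilde\varphi,D\tilde\varphi)\big)\,d\xx=0 .
\end{equation}
Consider a point of $\Omega$ at which $\psi>0$. If $\tilde\varphi$ is subsonic
there, then $\cR>0$ by Lemma \ref{lem:R1}. At almost every other such point,
$\tilde\varphi=\varphi_\infty$ by (C3). Also
$D\tilde\varphi=D\varphi_\infty$ almost everywhere on the set
$\{\tilde\varphi=\varphi_\infty\}$. So $\cR>0$ by (C1) and
Lemma \ref{lem:R2}.

Thus the integrand in \eqref{eq:key} is positive almost everywhere in
$\{\psi>0\}$. This open set must then be empty.
\end{proof}

\section{Applications to Three Transonic Shock Problems}\label{sec:6}

\subsection{Solutions with a single reflected shock}\label{sec:61}

After the normalization \eqref{eq:norm} and a rotation, the three problems have
the following common form.

\smallskip\noindent
\emph{The domain.} A straight wall lies on the line $\{\xi_2=V\}$, where $V>0$.
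The domain $\Lambda$ is either the half-plane $\{\xi_2>V\}$ or the sector
\[
\{\xi_2>V,\ \xx\cdot\be>0\},\qquad
\be=(\sin\tw,\cos\tw),\quad 0<\tw<\tfrac\pi2 .
\]
The vertex of the sector is $P_3=(-V\cot\tw,V)$, and its second side lies on
the symmetry line $\{\xx\cdot\be=0\}$. The slip condition reads
\begin{equation}\label{eq:slip}
\phi_{\xi_2}=V\ \text{ on the wall},\qquad
\partial_{\be}\phi=0\ \text{ on the symmetry line}.
\end{equation}
The solution is prescribed on a given closed set $K_0$. This set is the region
ahead of the incident shocks, and it may be empty.

\smallskip\noindent
\emph{The ends of the reflected shock.} The right end is either a given point
$(x_+,V)$ with $x_+>0$, or lies at infinity. In the half-plane, the left end is
either a given point $(x_-,V)$ with $x_-<0$, or lies at infinity. In the
sector, the left end is not given. It may be $P_3$, and then the shock is
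\emph{attached}. It may also be another point $P_2$ of the symmetry line, and
then the shock is \emph{detached}. A detached shock is required to be $C^1$ up
to $P_2$ and orthogonal to the symmetry line there. The given finite ends,
together with $P_3$ in the case of the sector, are called the \emph{marked
points}.

\smallskip\noindent
\emph{The supersonic zones.} The constant states that satisfy the slip
condition on the wall and lie behind a plane shock are
\[
\phi_a=a\xi_1+V\xi_2-\Psi\big(\sqrt{a^2+V^2}\big),\qquad a\in\R .
\]
The state $\phi_a$ is subsonic exactly in a closed disc centered at $(a,V)$,
its \emph{sonic disc}. If $\phi_a$ vanishes at $(x,V)$, then
Lemma \ref{lem:shock}(i) gives $ax>a^2$. That is,
\begin{equation}\label{eq:ax}
a\text{ and }x\text{ have the same sign},\qquad 0<|a|<|x| .
\end{equation}
Among the states $\phi_a$ that vanish at a marked point $P$, if there are any,
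the one of least density is the \emph{weak state} at $P$. Suppose that it is
supersonic at $P$. The \emph{zone} of $P$ is then the open curvilinear triangle
with vertex $P$ bounded by the wall, the line $\{\phi_a=0\}$, and the boundary
of the sonic disc. Otherwise $P$ has no zone.

An end at infinity always has a zone. It is the half-strip, on the side of that
end, bounded by the wall, the line $\{\phi_0=0\}$, and the sonic disc of the
state $\phi_0$. The closure of a left zone meets the wall only in
$\{\xi_1<0\}$, and the closure of a right zone only in $\{\xi_1>0\}$.

\begin{defi}\label{def:single}
A weak solution $\varphi$ in $\Lambda$ is a \emph{single-shock solution} if
there is a simple $C^1$ curve $\Gsh\subset\Lambda$, with ends as above, such
that the domain $\cD$ between $\Gsh$ and the wall has the following properties.
\begin{enumerate}[(i)]
\item $\cD$ is disjoint from $K_0$. The function $\varphi$ takes its prescribed
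values on $K_0$, and $\varphi=\varphi_\infty$ in
$\Lambda\setminus(K_0\cup\cD)$.
\item The restriction of $\varphi$ to $\overline\cD$ is $C^1$, except possibly
at the ends of $\Gsh$. It satisfies \eqref{eq:RH} on $\Gsh$ and
\eqref{eq:slip} on the rest of $\partial\cD$, apart from these ends.
\item $\cD$ contains some of the zones, possibly none, and in each of these
$\phi$ equals the corresponding constant state. The set $\Omega$ obtained by
removing their closures from $\cD$ is bounded. In $\Omega$, the function
$\varphi$ is $C^2$ and strictly subsonic.
\end{enumerate}
\end{defi}

Since $\Omega$ is bounded, the zone of an end at infinity is always present.
The zone of a marked point may be absent, as it would be for a strong shock or
a detached one.

Let $\varphi$ be a single-shock solution. If an end lies at infinity, we cut
$\cD$ by a vertical segment across its half-strip, so far out that $\Omega$ is
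not affected. We keep the notation $\cD$ and $\Gsh$ for the truncated objects.
Framework (A) then holds, and $F\subset\{q_2=V\}$. The arc $\Gamma$ consists of
a closed segment $\Gw$ of the wall, the vertical segments if there are any,
and, for a detached shock, the closed segment $\Gsy=P_2P_3$. Let $A$ and $B$
denote the left and right endpoints of $\Gsh$.

\begin{lem}\label{lem:bdry}
Let $w=w_{\bq,k}$.
\begin{enumerate}[\rm(a)]
\item If $q_2<V$, then $w$ has no local maximum on $\Gw\setminus\{A,B\}$, and
no local minimum on a vertical segment above the wall.
\item If $q_2>V$, then $w$ has no local minimum on $\Gw$ or on a vertical
segment, except possibly at $A$ and $B$.
\item Let $q_2>V$ and $k>\Psi(|\bq|)$. If $w$ has a negative local minimum at
$B$, then $q_1\ge0$. If the shock is not detached and $w$ has a negative local
minimum at $A$, then $q_1\le0$.
\item Let the shock be detached. If $\bq\cdot\be>0$, then $w$ has no local
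minimum on $\Gsy$. If $\bq\cdot\be<0$, then $w$ has no local maximum on $\Gsy$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Gw\setminus\{A,B\}$ and on the vertical segments, $w_{\xi_2}=V-q_2$. From
each of these points, other than the top of a vertical segment, one can move
upward within $\overline\cD$. This includes $P_3$ for a detached shock, because
the interior angle there is $\pi-\tw>\pi/2$. On a vertical segment above the
wall one can also move downward. This proves (a) and (b).

For (c), first let the endpoint be $(x,V)$. There $\phi=0$. Since
$k>\Psi(|\bq|)>|\bq|^2>q_2V$,
\[
w(x,V)=k-q_1x-q_2V>-q_1x .
\]
A negative value forces $q_1x>0$, which is the claim. Next let the endpoint be
the top of a vertical segment. Near it the shock is horizontal, and
$w_{\xi_1}=-q_1$ along the shock. A local minimum forces $q_1\ge0$ at $B$ and
$q_1\le0$ at $A$.

For (d), we have $\partial_{\be}w=-\bq\cdot\be$ on $\Gsy\setminus\{P_2\}$, and
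$\be$ points into $\cD$ at these points, including $P_3$. The shock leaves
$P_2$ in the direction $\be$, and $w=k-\bq\cdot\xx$ on it. So the derivative of
$w$ along the shock at $P_2$ is also $-\bq\cdot\be$.
\end{proof}

\begin{prop}\label{prop:verify}
Every single-shock solution satisfies $\phi<0$ and \eqref{eq:polar} in $\cD$.
\end{prop}

\begin{proof}
\textbf{1. The sign of $\phi$.} Let $\varepsilon>0$. Put
$\bq=-\varepsilon\be$ if the shock is detached, and $\bq=(0,-\varepsilon)$
otherwise. Then $\bq\notin F$, so by Lemma \ref{lem:mp} the function
$w=w_{\bq,0}$ attains its maximum on $\partial\cD$. By
Lemma \ref{lem:bdry}(a),(d), and because $w$ increases upward along the
vertical segments, the maximum is attained on $\overline{\Gsh}$. There
$\phi=0$. Letting $\varepsilon\to0$ gives $\phi\le0$.

Since $0\notin F$, Lemma \ref{lem:mp} also applies to $\phi$ itself. By
\eqref{eq:RH}, $\phi$ is not constant. Hence $\phi<0$ in $\cD$.

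\smallskip
\textbf{2. Condition (B).} Let $E$ consist of the lines $\{q_1=0\}$,
$\{q_2=V\}$ and, in the case of the sector, $\{\bq\cdot\be=0\}$. Let
$\bq\notin E$ and $k>\Psi(|\bq|)$.

Suppose that the shock is not detached. If $q_2<V$, we take $\Gamma_w=\Gw$, by
Lemma \ref{lem:bdry}(a). If $q_2>V$, then Lemma \ref{lem:bdry}(b),(c) allow us
to take $\Gamma_w=\{B\}$ when $q_1>0$, and $\Gamma_w=\{A\}$ when $q_1<0$.

Suppose that the shock is detached. By Lemma \ref{lem:bdry}, we can choose
$\Gamma_w$ as follows:
\[
\begin{array}{c|cc}
 & \bq\cdot\be<0 & \bq\cdot\be>0\\ \hline
q_2<V & \Gsy\cup\Gw & \Gw\\
q_2>V & \Gsy & \{B\}
\end{array}
\]
In the lower left case, both components of $\be$ are positive, so $q_1<0$. Then
Lemma \ref{lem:bdry}(c) excludes a negative local minimum at $B$.

Thus (B) holds, and Theorem \ref{thm:polar} gives \eqref{eq:polar}.
\end{proof}

We next show that all single-shock solutions contain the same zones. The proof
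uses plane shocks as barriers, in the spirit of \cite{EL,El}.

\begin{lem}\label{lem:zone}
Let $\varphi$ be a single-shock solution. Suppose that the weak state $\phi_a$
exists at a marked point $P=(x,V)$. Then $P$ is an end of $\Gsh$. If $P$ has a
zone, then this zone is present in $\varphi$.
\end{lem}

\begin{proof}
\textbf{1.} We first show that $\phi\ge\phi_a$ in $\cD$. For $\varepsilon>0$,
let
\[
\bq=(a,V+\varepsilon),\qquad k=\Psi(|\bq|)+\varepsilon,\qquad w=w_{\bq,k}.
\]
Then $\bq\notin F$, and $w\to\phi-\phi_a$ uniformly as $\varepsilon\to0$. In
the case of the sector, $\bq\cdot\be>0$. Indeed, $P_3\cdot\be=0$, and by
\eqref{eq:ax} the point $(a,V)$ lies to the right of $P_3$.

By \eqref{eq:ax}, $q_1$ has the sign of $x$. Lemmas \ref{lem:nomin} and
\ref{lem:bdry}(b)--(d) now show that $w$ can have a negative local minimum on
$\partial\cD$ only at $P$, and only if $P$ is an end of $\Gsh$. In that case
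$\phi(P)=\phi_a(P)=0$, so $w(P)\to0$ as $\varepsilon\to0$. By
Lemma \ref{lem:mp}, the minimum of $w$ is attained on $\partial\cD$. Letting
$\varepsilon\to0$, we obtain $\phi\ge\phi_a$.

\smallskip
\textbf{2.} The point $P$ can fail to be an end only if $P=P_3$ and the shock
is detached. Then Step 1 gives $\phi(P_3)\ge0$, while $\phi_{\xi_2}(P_3)=V>0$.
So $\phi>0$ somewhere in $\cD$, contrary to Proposition \ref{prop:verify}.
Hence $P$ is an end.

\smallskip
\textbf{3.} Let $\phi_a$ be supersonic at $P$. On $\Gw$,
\[
a(\xi_1-x)\le\phi\le0,\qquad \phi(P)=0 .
\]
By the mean value theorem, there are points $Q_m\in\Gw\setminus\{P\}$ tending
to $P$ at which $\phi_{\xi_1}$ lies between $0$ and $a$. On the wall,
$|D\varphi|=|\phi_{\xi_1}-\xi_1|$. So \eqref{eq:ax} gives
\[
\liminf_{m\to\infty}|D\varphi(Q_m)|\ge|x-a|,\qquad
\varphi(Q_m)\to\varphi_\infty(P).
\]
The numbers $|x-a|$ and $\varphi_\infty(P)$ are the pseudo-speed and the
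pseudo-potential of the weak state at $P$, and they violate \eqref{eq:sub}.
Hence $\varphi$ is supersonic at $Q_m$ for large $m$, and $Q_m$ does not belong
to $\overline\Omega$.

So $Q_m$ lies in the closure of a zone that is present. This cannot be the zone
of the opposite end, which meets the wall on the other side of $\{\xi_1=0\}$.
It is therefore the zone of $P$.
\end{proof}

\begin{thm}\label{thm:unique}
For given data as in {\rm\S\ref{sec:61}}, there is at most one single-shock
solution.
\end{thm}

\begin{proof}
Let $\varphi$ and $\tilde\varphi$ be two such solutions, with subsonic regions
$\Omega$ and $\tilde\Omega$. Let $K$ be the union of $K_0$ and the closures of
all the zones. By Lemma \ref{lem:zone}, both solutions contain every zone.
Hence $\varphi=\tilde\varphi$ on $K$, and $\Omega$ and $\tilde\Omega$ are
disjoint from $K$. Moreover, $\varphi=\varphi_\infty$ outside $K\cup\Omega$,
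and $\tilde\varphi=\varphi_\infty$ outside $K\cup\tilde\Omega$.

We check the hypotheses of Theorem \ref{thm:comp}. Condition (C1) is
Proposition \ref{prop:verify}. The same proposition gives
$\tilde\varphi\le\varphi_\infty$ outside $K$, and (C2) follows. Each point of
$\Omega$ either lies in $\tilde\Omega$ or satisfies
$\tilde\varphi=\varphi_\infty$, which is (C3). Therefore
$\tilde\varphi\le\varphi$. Exchanging the two solutions gives
$\varphi\le\tilde\varphi$.
\end{proof}

\subsection{The Prandtl--Meyer reflection}

A uniform stream with density $\rho_\infty$ and velocity $(u_\infty,0)$,
$u_\infty>0$, meets at time $t=0$ a symmetric wedge of half-angle
$\tw\in(0,\pi/2)$. The problem is posed in
$\{\xi_2>\max(0,\xi_1\tan\tw)\}$. Far along the wedge, the flow is the normal
reflection of the stream.

Move the origin to $(u_\infty,0)$ and rotate by the angle $-\tw$. This gives
the sector of \S\ref{sec:61}, with
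\[
V=u_\infty\sin\tw,\qquad K_0=\emptyset,
\]
and with the right end at infinity. Its zone is the region of normal
reflection. The only marked point is the vertex. The weak state there is the
state behind the weak steady oblique shock.

Let $u_\infty>c_\infty$, and let $\tw^{\rm d}$ be the detachment angle of the
stream. By \cite[Theorem 2.15]{BCF}, an admissible solution exists for each
$\tw\in(0,\tw^{\rm d})$; see also \cite[\S7.2]{CFX}. It has an attached $C^1$
entropy shock, which is tangent to the weak steady shock at the vertex. It is
$C^1$ behind the shock, equals the corresponding constant states in the zones,
and is smooth and strictly subsonic in the remaining bounded region. It is thus
a single-shock solution, and Theorem \ref{thm:unique} gives our main result.

\begin{thm}\label{thm:PM}
For all $\rho_\infty,u_\infty>0$ and $\tw\in(0,\pi/2)$, the Prandtl--Meyer
problem has at most one single-shock solution. If $u_\infty>c_\infty$ and
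$0<\tw<\tw^{\rm d}$, it has exactly one, namely the admissible solution of
{\rm\cite{BCF}}. In particular, the admissible solution is unique, and in this
range there is no single-shock solution with a strong or a detached shock.
\end{thm}

\subsection{The Riemann problem with four shocks}

In \cite{CCHLW}, the initial data consist of four constant states separated by
shocks, and are symmetric with respect to a line. The problem is reduced to a
half-plane, with the slip condition on that line. The middle state moves
perpendicularly toward the line, and we take it as $\varphi_\infty$. Two
incident shocks separate it from two lateral states of lower density, which
move along the line.

In our coordinates, $\Lambda=\{\xi_2>V\}$, where $V$ is the speed of the middle
state. The set $K_0$ is the closure of the regions of the two lateral states.
A lateral state has a velocity $(b,V)$ directed toward the middle state, so
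that $b<0$ on the right and $b>0$ on the left. The incident shock advances into
the lateral state. It therefore lies on a line $b\xi_1+V\xi_2=-\kappa$ with
$\kappa>0$, and meets the wall at a point $(x,V)$ with $bx<0$. Thus the two
reflection points satisfy $x_-<0<x_+$, as \S\ref{sec:61} requires. If an
incident angle is zero, the corresponding end lies at infinity.

For incident angles below the detachment angle, \cite{CCHLW} constructs
admissible solutions. They have one reflected entropy shock joining the two
ends, equal the weak states in the zones, are $C^1$ behind the shock, and are
smooth and strictly subsonic in the remaining region. They are single-shock
solutions, so Theorem \ref{thm:unique} yields the following.

\begin{thm}\label{thm:four}
The reduced four-shock Riemann problem has at most one single-shock solution.
In particular, the admissible solutions constructed in {\rm\cite{CCHLW}} are
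unique.
\end{thm}

\subsection{Regular reflection by a wedge}

A plane shock separates a gas at rest, of density $\rho_0$, from a state of
density $\rho_1>\rho_0$, velocity $(u_1,0)$ and sound speed $c_1$. It hits a
symmetric wedge of half-angle $\tw$ head on. In self-similar coordinates the
incident shock lies on $\{\xi_1=\xi_1^0\}$, where
$\xi_1^0=\rho_1u_1/(\rho_1-\rho_0)>u_1$.

We take the moving state as $\varphi_\infty$, and let $K_0$ be the closure of
the region of the gas at rest. Moving the origin to $(u_1,0)$ and rotating, we
obtain the sector of \S\ref{sec:61}, with
\[
V=u_1\sin\tw,\qquad x_+=\frac{\xi_1^0}{\cos\tw}-u_1\cos\tw>0 .
\]

Let $\tw^{\rm d}$ now denote the detachment angle for regular reflection. By
\cite[Theorems 2.6.7 and 2.6.9]{CF18}, in the form stated in
\cite[\S7.1]{CFX}, there is $\tw^{\rm c}\in[\tw^{\rm d},\pi/2)$ with the
following properties. An admissible solution with a detached shock exists for
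each $\tw\in(\tw^{\rm c},\pi/2)$, and one can take $\tw^{\rm c}=\tw^{\rm d}$ if
$u_1\le c_1$. If $\tw^{\rm c}>\tw^{\rm d}$, then for $\tw=\tw^{\rm c}$ there is
a solution with an attached shock, which is Lipschitz at the vertex. All of
these are single-shock solutions.

\begin{thm}\label{thm:RR}
For every incident shock and every $\tw\in(0,\pi/2)$, the reflection problem
has at most one single-shock solution, attached or detached. It has exactly one
if $\tw>\tw^{\rm c}$, and also if $\tw=\tw^{\rm c}>\tw^{\rm d}$.
\end{thm}

\begin{proof}
Combine Theorem \ref{thm:unique} with the existence results just quoted.
\end{proof}

\begin{rem}
For admissible solutions, whose shocks are convex and detached, this is the
uniqueness theorem of \cite{CFXu,CFXp}. Theorem \ref{thm:RR} removes the
convexity and monotonicity assumptions, and also covers attached shocks and the
critical angle.
\end{rem}

\appendix
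\section{Paths in a Closed Jordan Domain}

\begin{lem}\label{lem:path}
Let $\cD$ be a bounded Jordan domain, and let $U$ be a connected, relatively
open subset of $\overline\cD$. Any two distinct points of $U$ can be joined by
a simple arc in $U$ that lies in $\cD$, except possibly for its endpoints.
\end{lem}

\begin{proof}
By the Schoenflies theorem, we may assume that $\cD$ is the unit disc. Then $U$
is locally path connected, so some path $g:[0,1]\to U$ joins the two points.
For small $\varepsilon>0$, the path
$t\mapsto\big(1-\varepsilon t(1-t)\big)g(t)$ lies in $U$, has the same
endpoints, and lies in the open disc for $0<t<1$. Its image contains a simple
arc with the same endpoints.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCF} M.~Bae, G.-Q.~Chen, M.~Feldman,
\emph{Prandtl--Meyer Reflection Configurations, Transonic Shocks, and Free
Boundary Problems}, Mem. Amer. Math. Soc. 301 (2024); arXiv:1901.05916.

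\bibitem{CCHLW} G.-Q.~Chen, A.~Cliffe, F.~Huang, S.~Liu, Q.~Wang,
Global solutions of the two-dimensional Riemann problem with four-shock
interactions for the Euler equations for potential flow, arXiv:2305.15224.

\bibitem{CF10} G.-Q.~Chen, M.~Feldman,
Global solutions of shock reflection by large-angle wedges for potential flow,
\emph{Ann. of Math.} 171 (2010), 1067--1182.

\bibitem{CF12} G.-Q.~Chen, M.~Feldman,
Comparison principles for self-similar potential flow,
\emph{Proc. Amer. Math. Soc.} 140 (2012), 651--663.

\bibitem{CF18} G.-Q.~Chen, M.~Feldman,
\emph{The Mathematics of Shock Reflection-Diffraction and von Neumann's
Conjectures}, Annals of Mathematics Studies 197, Princeton University Press,
2018.

\bibitem{CFX} G.-Q.~Chen, M.~Feldman, W.~Xiang,
Convexity of self-similar transonic shocks and free boundaries for the Euler
equations for potential flow, \emph{Arch. Ration. Mech. Anal.} 238 (2020),
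47--124; arXiv:1803.02431.

\bibitem{CFXu} G.-Q.~Chen, M.~Feldman, W.~Xiang,
Uniqueness and stability for the shock reflection-diffraction problem for
potential flow, arXiv:1904.00114.

\bibitem{CFXp} G.-Q.~Chen, M.~Feldman, W.~Xiang,
Uniqueness and stability of regular shock reflection-diffraction configurations
by wedges for potential flow, preprint, 2026.

\bibitem{El} V.~Elling,
Non-existence of strong regular reflections in self-similar potential flow,
\emph{J. Differential Equations} 252 (2012), 2085--2103; arXiv:1104.0330.

\bibitem{EL} V.~Elling, T.-P.~Liu,
Supersonic flow onto a solid wedge,
\emph{Comm. Pure Appl. Math.} 61 (2008), 1347--1448.

\bibitem{Pr} L.~Prandtl,
Allgemeine \"Uberlegungen \"uber die Str\"omung zusammendr\"uckbarer
Fl\"ussigkeiten, \emph{Z. Angew. Math. Mech.} 16 (1936), 129--142.

\end{thebibliography}

\end{document}
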